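\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\gl}{\lambda}
\newcommand{\gep}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\trel}{t_{\rm rel}}

\title[Hysteresis for disordered pinning dynamics]{Contact angle hysteresis in the scaling limit of disordered polymer pinning dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the heat-bath dynamics of a $1+1$-dimensional polymer above a wall with i.i.d.\ pinning rewards, and we determine its quenched diffusive scaling limit in every phase. In the localized phase, a droplet evolves by the heat equation, and its contact points obey a law with hysteresis. They advance with a slope $d_+$, recede with a slope $d_-$, and do not move while the slope lies in between. The two slopes are given by the moments of order $+1/2$ and $-1/2$ of the partition function. For any non-degenerate disorder they lie strictly on either side of the slope predicted by the quenched free energy. We prove that this free boundary problem has a unique solution, and that the dynamics has a cutoff at an explicit time of order $L^2$ which depends only on $d_-$. In the delocalized phase and at criticality, the limit is the heat equation.
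\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Pinning dynamics on a random substrate}

The pinning model describes a random walk path that is rewarded for touching a wall. When the rewards are random, it is one of the basic models for the effect of disorder on a phase transition, and its equilibrium theory is well developed \cite{Gia}.

The mathematical work on its dynamics has dealt with a constant reward $\gl$, for which the transition occurs at $\gl=2$. Mixing times were studied in \cite{MR,CMT,Yang} and metastability in \cite{LT,LY}. Lacoin \cite{Lac} asked how a macroscopic profile relaxes on the diffusive scale. He obtained the heat equation for $\gl<2$ and a contracting Stefan problem for $\gl=\infty$. For $2<\gl<\infty$ he conjectured a free boundary problem in which the polymer meets the wall with its equilibrium slope $1-2/\gl$.

We answer the same question for the disordered model. The usual assumption of local equilibrium suggests that one should keep Lacoin's problem and compute the slope from the quenched free energy. We show that this is wrong for every non-degenerate disorder, in the whole localized phase. The contact points fall out of equilibrium, and the limit equation is of a different type.

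\subsection{A free boundary problem with hysteresis}

Let $(l(t),r(t))\subset[-1,1]$ be the interval on which the limit profile $f(\cdot,t)$ is positive. We find that
\begin{equation}\label{fbp}
\begin{cases}
\partial_tf=f_{xx} &\text{on } (l(t),r(t)),\\
f_x(l(t),t)\in[d_-,d_+],\\
f_x(l(t),t)=d_+ &\text{if } l'(t)<0,\\
f_x(l(t),t)=d_- &\text{if } l'(t)>0,
\end{cases}
\end{equation}
with the mirror conditions at $r(t)$. A contact point that has reached an end of $[-1,1]$ cannot advance further, and its slope may then exceed $d_+$.

This is the law of \emph{contact angle hysteresis}, which is observed for drops on heterogeneous surfaces. Here it is derived from a reversible dynamics at positive temperature, with formulas for the advancing slope $d_+$ and the receding slope $d_-$.

\section{Model and results}

\subsection{The disordered polymer and its dynamics}

For an even integer $L$, let $\Omega_L$ be the set of paths $\eta:\{-L,\dots,L\}\to\bbZ_+$ with $\eta_{\pm L}=0$ and $|\eta_{x+1}-\eta_x|=1$. Such a path can touch the wall only at even sites. The environment $\gl=(\gl_x)_{x\in2\bbZ}$ is a sequence of i.i.d.\ positive variables with law $\bbP$. We assume throughout that
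\begin{equation}\label{moments}
\bbE[\gl_0^\theta]<\infty\quad\text{for all }\theta\in\bbR .
\end{equation}
This includes the standard choice $\gl_x=e^{\beta\omega_x+h}$ with Gaussian or bounded $\omega_x$. The equilibrium measure $\pi_L$ gives to $\eta$ a probability proportional to $\prod_{|x|<L:\,\eta_x=0}\gl_x$.

The dynamics flips corners, with the time normalization of \cite{Lac}. A flip at $x$ from height $2$ to height $0$ has rate $2\gl_x/(1+\gl_x)$, and the reverse flip has rate $2/(1+\gl_x)$. Flips to height $-1$ are forbidden, and all other flips have rate $1$. This chain is reversible for $\pi_L$. We denote it by $\eta(x,t)$, interpolate linearly in $x$, and set
$$\bar\eta^L(x,t):=L^{-1}\eta(Lx,L^2t).$$

\subsection{The advancing and receding slopes}

Let $Y$ be the simple random walk from $0$, and set
$$Q(j,h):=P(Y_1>0,\dots,Y_{j-1}>0,\ Y_j=h),\qquad K(j):=Q(j,0).$$
For even $u<v$, the partition function is
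$$Z_{u,v}:=\sum_{N\ge1}\ \sum_{u=x_0<\dots<x_N=v}\ \prod_{i=1}^NK(x_i-x_{i-1})\gl_{x_i},$$
where the $x_i$ are even. We put $Z_{u,u}:=1$. Taking limits along even $N$, define
$$F(\theta):=\lim_{N\to\infty}\frac1{\theta N}\log\bbE[Z_{0,N}^\theta]\quad(\theta\ne0),\qquad F(0):=\lim_{N\to\infty}\frac1N\bbE[\log Z_{0,N}].$$
These limits exist and are non-negative (Section \ref{secenv}). The quenched free energy is $F(0)$, and the model is \emph{localized} when $F(0)>0$. Set
\begin{equation}\label{slopes}
d_\pm:=\sqrt{1-e^{-2F(\pm1/2)}},\qquad d_0:=\sqrt{1-e^{-2F(0)}}.
\end{equation}
The number $d_0$ is the equilibrium contact slope. For constant $\gl\ge 2$, all three slopes equal $1-2/\gl$.

\begin{proposition}\label{window}
If $F(0)=0$, then $d_-=d_+=0$. If $F(0)>0$, then $0<d_-\le d_+<1$. If in addition $\gl_0$ is not constant, then $d_-<d_0<d_+$.
\end{proposition}

\subsection{Solving the free boundary problem}

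We call $f_0:[-1,1]\to\bbR_+$ \emph{admissible} if it is $1$-Lipschitz, if $\{f_0>0\}$ is a non-empty interval $(l_0,r_0)\subset(-1,1)$, and if $f_0$ is strictly monotone on one-sided neighborhoods of $l_0$ and $r_0$. As in \cite{Lac}, there is a single droplet. We require neither smoothness nor any condition on the initial slopes.

We read \eqref{fbp} with one-sided derivatives. Let $\underline l'(t)$ and $\overline l'(t)$ be the lower and upper limits of $(l(t)-l(s))/(t-s)$ as $s\uparrow t$. Let $\underline p(t)$ and $\overline p(t)$ be those of $f(l(t)+z,t)/z$ as $z\downarrow0$.

\begin{definition}\label{defsol}
A continuous function $f:[-1,1]\times[0,\infty)\to\bbR_+$, $1$-Lipschitz in $x$, is a \emph{solution} of \eqref{fbp} if the following holds. There are $T^*\in(0,\infty]$ and continuous functions $-1\le l<r\le1$ on $[0,T^*)$ such that
$$\{f>0\}=\{(x,t):\ t<T^*,\ l(t)<x<r(t)\}.$$
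On this set $f$ solves the heat equation for $t>0$. For every $t\in(0,T^*)$,
\begin{equation}\label{sub}
\overline l'(t)<\infty\ \Rightarrow\ \underline p(t)\ge d_-,\qquad\quad \overline l'(t)<0\ \Rightarrow\ \underline p(t)\ge d_+,
\end{equation}
and, provided that $l(t)>-1$,
\begin{equation}\label{super}
\underline l'(t)>-\infty\ \Rightarrow\ \overline p(t)\le d_+,\qquad\quad \underline l'(t)>0\ \Rightarrow\ \overline p(t)\le d_-.
\end{equation}
Finally, $f(-x,t)$ also satisfies \eqref{sub} and \eqref{super}.
\end{definition}

\begin{theorem}\label{wellposed}
Suppose that $F(0)>0$. For every admissible $f_0$, problem \eqref{fbp} has a unique solution with $f(\cdot,0)=f_0$, and its extinction time $T^*$ is finite.
\end{theorem}

\subsection{The scaling limit}

The following is our main result.

\begin{theorem}\label{main}
The following holds for $\bbP$-almost every environment. Suppose that the initial conditions satisfy $\bar\eta^L(\cdot,0)\to f_0$ uniformly.
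\begin{enumerate}[(i)]
\item If $F(0)>0$, assume that $f_0$ is admissible, and let $f$ be the solution of \eqref{fbp} with the slopes \eqref{slopes}.
\item If $F(0)=0$, let $f$ be the solution of the heat equation on $[-1,1]$ with initial condition $f_0$ and zero boundary values.
\end{enumerate}
Then, for every $T>0$,
$$\lim_{L\to\infty}\ \sup_{x\in[-1,1],\,t\le T}|\bar\eta^L(x,t)-f(x,t)|=0\quad\text{in probability.}$$
\end{theorem}

\begin{rem}
Suppose that $f_0\in C^1([l_0,r_0])$ and that $f_0'(l_0)$ and $-f_0'(r_0)$ lie in $(d_-,d_+)$. For small times, the heat flow on the fixed interval $(l_0,r_0)$ satisfies Definition \ref{defsol}. Our uniqueness proof is local in time, so the contact points stay still for a positive macroscopic time, even when the slope differs from $d_0$. For constant $\gl>2$ the interval $(d_-,d_+)$ is empty, and \eqref{fbp} reduces to the problem conjectured in \cite[Section 2.7]{Lac}.
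\end{rem}

\subsection{The mixing time}

Let $T^L_{\rm mix}(\gep)$ be the first time at which the law of the dynamics is within total variation distance $\gep$ of $\pi_L$ for every initial condition.

\begin{theorem}\label{cutoff}
Suppose that $F(0)>0$. For $\bbP$-almost every environment and every $\gep\in(0,1)$,
\begin{equation}\label{tstar}
\lim_{L\to\infty}\frac{T^L_{\rm mix}(\gep)}{L^2}=\min_{t\ge0}\Big\{t+\frac{16}{\pi^3d_-}\sum_{j\ge0}\frac{(-1)^j}{(2j+1)^3}e^{-(2j+1)^2\pi^2t/4}\Big\}.
\end{equation}
\end{theorem}

\subsection{Discussion of the exponents $\pm1/2$}

We give here the heuristic behind \eqref{slopes}. Set
$$\sigma(p):=-\tfrac12\log(1-p^2),\qquad R^\sigma_{u,v}:=Z_{u,v}\,e^{-\sigma(v-u)},$$
so that $\sigma(d_\pm)=F(\pm1/2)$. Suppose that the polymer leaves the wall with slope $p$. Moving its last contact from $u$ to $v$ multiplies the Gibbs weight by roughly $R^{\sigma(p)}_{u,v}$. The contact point therefore behaves like a walk in a tilted random potential.

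For $p>d_0$ the tilt makes the droplet advance, but strongly attractive stretches of length $O(\log L)$ act as traps. If $F(\kappa)=\sigma(p)$, the deepest trap in a macroscopic interval holds the contact point for a time $L^{1/\kappa+o(1)}$. When $\kappa>1/2$ this delay is invisible on the scale $L^2$, and when $\kappa<1/2$ it is infinite on that scale. Weakly attractive stretches slow down a receding contact point in the same way, which gives the exponent $-1/2$.

Two difficulties stand between this picture and a proof. The contact point is not Markovian, since contacts can appear anywhere. Moreover, the slope must be controlled at all scales between $\log L$ and $L$, while the contact point is stuck for times as long as $L^{2-\gep}$. We handle the first difficulty with a relaxation time estimate for small blocks, and the second with barriers that pause at each trap.

\subsection{Hysteresis and statistical mechanics}

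The explanation of hysteresis by surface defects is classical in physics, see Joanny and de Gennes \cite{JdG}. It has been made rigorous by homogenization in models without thermal noise, where an energy barrier is never crossed \cite{AD,CM}. Rate-independent droplet motion is studied in \cite{FKP}. For $d_-=d_+$, problem \eqref{fbp} is the flame propagation problem of Caffarelli and V\'azquez \cite{CV}, which was homogenized in one-dimensional random media in \cite{CLM}.

The exponent $\kappa$ above is the one of Kesten, Kozlov and Spitzer \cite{KKS}. Lubensky and Nelson \cite{LN} used such a walk as an effective model for the unzipping of DNA, and predicted anomalous dynamics. Negative moments of $Z_{0,N}$ appear in the equilibrium theory of the localized phase \cite{GT}. We know of no earlier scaling limit for the disordered pinning dynamics.

Our proof borrows several tools. The decomposition of a chain according to its contacts follows the idea of Martin and Randall \cite{MR}, see also \cite{JSTV}. Controlling an interface by a curved deterministic barrier, through local comparisons, is in the spirit of \cite{CMST}. The identification of the limit follows the viscosity scheme of \cite{BS}, and uniqueness uses doubling of variables \cite{CIL}.

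\subsection{Organization of the paper}

Section \ref{secuniq} proves uniqueness for \eqref{fbp}. Section \ref{secprel} gathers estimates on the environment, and Section \ref{secblock} studies blocks of polylogarithmic length. Section \ref{secbar} turns these estimates into macroscopic barriers. Theorems \ref{wellposed} and \ref{main} are proved in Section \ref{secmain}, and Theorem \ref{cutoff} in Section \ref{seccut}. The Appendix contains the proof of Proposition \ref{window} and a lemma on the heat equation.

\section{Proof of uniqueness in Theorem \ref{wellposed}}\label{secuniq}

We extend all profiles by $0$ outside $[-1,1]$, and we say \emph{caloric} for ``solving the heat equation''. A continuous non-negative function that is caloric where it is positive is a subsolution of the heat equation everywhere.

\subsection{Level sets}

\begin{lemma}\label{level}
Let $f\ge0$ be continuous on $\bbR\times[0,\infty)$, zero for $|x|\ge1$, and caloric on $\{f>0,\ t>0\}$. Let $c\ge0$. If $\{f(\cdot,0)>c\}$ is an interval, then for every $t$ the set $\{f(\cdot,t)>c\}$ is an interval, possibly empty.
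\end{lemma}

\begin{proof}
Let $x_1<x_3$ be two points of $\{f(\cdot,t)>c\}$. By the maximum principle, every component of $\{f>c\}\cap(\bbR\times[0,t])$ reaches time $0$. This set is therefore connected. It contains a simple arc from $(x_1,t)$ to $(x_3,t)$ whose other points have times in $(0,t)$. Let $c'>c$ be the minimum of $f$ on the arc, and let $O$ be the closed region bounded by the arc and $[x_1,x_3]\times\{t\}$.

If $f<c'$ somewhere in $O$, pick $c''\in(c,c')$ above that value. An earliest point of $O$ where $f\le c''$ is not on the arc, and it contradicts the strong minimum principle. Hence $f\ge c'$ on $[x_1,x_3]\times\{t\}$.
\end{proof}

For admissible $f_0$, the lemma applies to all small $c$. So a solution is monotone near $l(t)$ and $r(t)$. It is strictly monotone there, because it is analytic in $x$ on $(l(t),r(t))$ for $t>0$. Thus $f(\cdot,t)$ is admissible for all $t<T^*$. It is therefore enough to show that two solutions $(f,l,r)$ and $(\hat f,\hat l,\hat r)$ with the same admissible initial condition agree for a short time.

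\subsection{Comparison of the contact points}

Choose $l_0<x_1<x_2<x_3$ such that $f_0$ is strictly increasing on $[l_0,x_3]$ and $q:=f_0'(x_2)$ exists and is positive. Choose $x_3'<x_2'<x_1'<r_0$ in the same way near $r_0$.

The function $G(z,t):=f(x_2+z,t)-f_0(x_2)-qz$ is caloric near the origin and $2$-Lipschitz in $z$, and $G(z,0)=o(|z|)$. The Brownian representation gives $G(z,t)=o(|z|+\sqrt t)$. The interior gradient estimate then gives $G_z=o(1)$ on $|z|\le\sqrt t$. Hence $G(\gep,t)-G(0,t)=o(\gep)$ as $(\gep,t)\to0$. We can thus fix $\gep_0<x_3-x_2$ such that, for all small $T$,
\begin{equation}\label{nondeg}
f(x_2+\gep,t)-f(x_2,t)\ge q\gep/2\qquad(0\le\gep\le\gep_0,\ t\le T),
\end{equation}
and likewise for $\hat f$. We take $T$ so small that, up to time $T$, both solutions are positive on $[x_1,x_1']$, and $l,\hat l$ stay within $\gep_0/2$ of $l_0$. We impose the mirror conditions near $r_0$. Set
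$$M:=\max\{|f-\hat f|(x,t):\ x\in\{x_2,x_2'\},\ t\le T\}.$$

\begin{lemma}\label{compare}
On $[0,T]$ we have $\hat l-l\le2M/q$.
\end{lemma}

\begin{proof}
If not, there is $\delta>0$ such that $\gep_1:=\max_{t\le T}(\hat l(t)-l(t)-\delta t)>2M/q$. For small $\rho>0$, let $(t_0,s_0)$ maximize
$$\hat l(s)-l(t)-\delta t-\frac{(t-s)^2}{2\rho}$$
over $[0,T]^2$. Then $\gep:=\hat l(s_0)-l(t_0)\in[\gep_1,\gep_0]$, and $t_0-s_0\to0$ as $\rho\to0$. Since $l(0)=\hat l(0)$, both $t_0$ and $s_0$ are positive for small $\rho$.

Shifting both times backwards by the same amount shows that $\hat l(t+s_0-t_0)\le l(t)+\gep$ for $(t_0-s_0)_+\le t\le t_0$. Therefore $f(x,t)$ and $\hat f(x+\gep,t+s_0-t_0)$ are both caloric inside
$$\{l(t)\le x\le x_2,\ (t_0-s_0)_+\le t\le t_0\}.$$
On the left side of this region the first function vanishes. On the right side, the second exceeds the first by at least $q\gep_1/2-M-o(1)$ as $\rho\to0$, by \eqref{nondeg}. On the bottom it also exceeds the first by a positive constant, because $f_0$ is strictly increasing on $[l_0,x_3]$. For small $\rho$ and some $\kappa>0$, the maximum principle gives
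\begin{equation}\label{slopecomp}
(1+\kappa)f(l(t_0)+z,t_0)\le\hat f(\hat l(s_0)+z,s_0)\quad\text{for small }z>0.
\end{equation}

Set $V:=(s_0-t_0)/\rho$. By maximality in each variable, the upper left derivative of $l$ at $t_0$ is at most $V-\delta$, and the lower left derivative of $\hat l$ at $s_0$ is at least $V$. Also $\hat l(s_0)>-1$. Let $d=d_-$ if $V>0$ and $d=d_+$ if $V\le0$. By \eqref{sub}, the lower slope of $f$ at $(l(t_0),t_0)$ is at least $d$. By \eqref{super}, the upper slope of $\hat f$ at $(\hat l(s_0),s_0)$ is at most $d$. Since $d>0$, this contradicts \eqref{slopecomp}.
\end{proof}

By symmetry, $|l-\hat l|$ and $|r-\hat r|$ are at most $CM$ on $[0,T]$, where $C$ does not depend on $T$. Hence $|f-\hat f|\le CM$ wherever one of the two functions vanishes, and so everywhere by the maximum principle.

Now $f-\hat f$ is caloric on $[x_1,x_1']\times(0,T]$ and vanishes at time $0$. It follows that $M\le CM\,\omega(T)$, where $\omega(T)$ bounds the probability that a Brownian motion started at $x_2$ or $x_2'$ leaves $(x_1,x_1')$ before time $2T$. For small $T$ this forces $M=0$, and then $f=\hat f$ up to time $T$. \qed

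\section{Preliminaries}\label{secprel}

\subsection{Monotonicity}\label{secmon}

We build all dynamics from the same rate $2$ Poisson clocks on the sites of $\bbZ$, each ring carrying a uniform mark $U\in[0,1]$. Suppose that the clock at $x$ rings and that both neighbors have height $h$. The new height at $x$ is $h+1$ if $U\le q$, and $h-1$ otherwise. Here $q=1$ for $h=0$, $q=1/(1+\gl_x)$ for $h=1$, and $q=1/2$ for $h\ge2$.

An update preserves the pointwise order of two paths, even when the upper path uses a smaller value of $\gl_x$, possibly $0$ (see \cite[Section 2]{CMT}). So two dynamics that are ordered on an interval remain ordered for as long as they are ordered at its endpoints. In particular, the equilibrium measures increase stochastically with their boundary values.

Outside $(-L,L)$ we extend $\eta$ by the frozen path $x\bmod2$, which is the lowest possible one. Upper comparisons then remain valid on intervals that are not contained in $[-L,L]$.

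\subsection{The environment}\label{secenv}

For even $j\ge2$ we have $K(j)\asymp j^{-3/2}$. For even $u<w<v$,
\begin{gather}
K(v-u)\gl_v\le Z_{u,v}\le\prod_{u<x\le v}\max(1,\gl_x),\label{Z1}\\
Z_{u,w}Z_{w,v}\le Z_{u,v}\le C(1+\gl_w^{-1})\min(w-u,v-w)^{3/2}Z_{u,w}Z_{w,v}.\label{Z2}
\end{gather}
The last bound is obtained by adding $w$ to each contact set that does not contain it. By supermultiplicativity and \eqref{Z1}, the limits $F(\theta)$ exist in $[0,\infty)$, and $F(0)=\sup_N\frac1N\bbE\log Z_{0,N}$. The function $F$ is non-decreasing by Jensen's inequality. It is continuous away from $0$, because $\theta F(\theta)$ is convex. Set
$$\Lambda_L:=\max_{|x|\le2L}\max(\gl_x,\gl_x^{-1}).$$

\begin{lemma}\label{env}
Almost surely, $\Lambda_L=L^{o(1)}$ and the following holds. For every $\sigma\ge0$ and every open interval $\cJ\subset(-1,1)$, there are $\gep,C>0$ such that, for all large $L$:
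\begin{enumerate}[(i)]
\item If $\sigma>F(1/2)$, then $\sum_{-2L\le u\le v\le2L}R^\sigma_{u,v}\le L^{2-\gep}$.
\item If $\sigma<F(-1/2)$, then $\sum_{-2L\le u\le v\le2L}1/R^\sigma_{u,v}\le L^{2-\gep}$.
\item If $\sigma<F(1/2)$, there are $u<v$ in $L\cJ$ with $v-u\le C\log L$ and $R^\sigma_{u,v}\ge L^{2+\gep}$.
\item If $\sigma>F(-1/2)$, there are $u<v$ in $L\cJ$ with $v-u\le C\log L$ and $R^\sigma_{u,v}\le L^{-2-\gep}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The claim on $\Lambda_L$ follows from \eqref{moments} and the Borel--Cantelli lemma. For the rest, by monotonicity it is enough to treat countably many $\sigma$ and $\cJ$.

For (i), choose $\theta\in(1/2,1)$ with $\sigma>F(\theta)$. Then $\bbE[(R^\sigma_{0,N})^\theta]$ is summable in $N$, so the sum in (i) has $\theta$-th moment at most $CL$. It exceeds $L^{2-2\gep}$ with probability at most $CL^{1-\theta(2-2\gep)}$. For small $\gep$ this is summable along powers of $2$, and the sum increases with $L$. The proof of (ii) is the same, with $F(-\theta)$.

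For (iii) and (iv), fix an even $j$ and define i.i.d.\ variables by, respectively,
$$X_i:=\log R^\sigma_{(i-1)j,ij}\quad\text{and}\quad X_i:=-\log\big(Cj^{3/2}(1+\gl_{ij}^{-1})R^\sigma_{(i-1)j,ij}\big).$$
By \eqref{Z2}, the sum $X_1+\dots+X_N$ is a lower bound on $\log R^\sigma_{0,Nj}$ in the first case and on $-\log R^\sigma_{0,Nj}$ in the second. Note that $Z_{0,j}/\gl_j$ is independent of $\gl_j$. So in both cases the assumption on $\sigma$ gives $\bbE[e^{X_1/2}]>1$ for large $j$.

Tilt the law of $X_1$ by $e^{X_1/2}$. Let $\mu$ be the tilted mean and $\mathsf h\ge0$ the relative entropy of the tilted law. Then $\mathsf h=\mu/2-\log\bbE[e^{X_1/2}]<\mu/2$. Pick $\delta,\alpha>0$ such that
$$\alpha(\mu-\delta)>2,\qquad \alpha(\mathsf h+\delta)<1,$$
and let $N=\lfloor\alpha\log L\rfloor$. By Cram\'er's lower bound, $X_1+\dots+X_N\ge N(\mu-\delta)$ with probability at least $e^{-N(\mathsf h+\delta)}\ge L^{-1+\gep'}$, for some $\gep'>0$. The interval $L\cJ$ contains at least $cL/\log L$ disjoint stretches of length $Nj$. The probability that they all fail is summable in $L$.
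\end{proof}

\subsection{Conventions}

From now on we fix an environment such that Lemma \ref{env} holds for it and for its mirror image. We take Proposition \ref{window} for granted, since its proof uses only Section \ref{secenv}. We work with the scales
$$m:=2\lceil(\log L)^2/2\rceil,\qquad k:=m^3,\qquad n:=m^5.$$
We write $A\lesssim B$ if $A\le C(\Lambda_L\log L)^CB$. This prefactor is $L^{o(1)}$. A quantity is \emph{negligible} if it is $O(L^{-j})$ for every $j$. Both notions are uniform in the sites and times involved.

\section{The polymer in a small block}\label{secblock}

A \emph{block} consists of even sites $a<b$ in $[-2L,2L]$ with $b-a\le2n^2$, even heights $h_a,h_b\ge0$, and a non-empty set $I$ of consecutive even sites in $(a,b)\cap[a+h_a,b-h_b]$. Its configurations are the non-negative paths $\xi$ on $[a,b]$ with boundary values $h_a,h_b$ whose contact set
$$A:=\{x\in(a,b):\ \xi_x=0\}$$
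is contained in $I$. The weight of $\xi$ is $2^{-(b-a)}\prod_{x\in A}\gl_x$, and $\nu$ is the corresponding probability measure. The block dynamics is the one of Section \ref{secmon}, with frozen ends and with $\gl_x$ replaced by $0$ outside $I$. We write $\cE$ for its Dirichlet form and $\trel$ for its inverse spectral gap.

The \emph{hull} of $\xi$ is the interval $J=[\min A,\max A]$, or $J=\emptyset$ if $A$ is empty. Let $W(J)$ be the total weight of the configurations with hull $J$. Then $W(\emptyset)\le1$ and
\begin{equation}\label{W}
W([u,v])=Q(u-a,h_a)\,\gl_uZ_{u,v}\,Q(b-v,h_b).
\end{equation}

For $h>0$, the ballot theorem gives $Q(j,h)=\frac hjP(Y_j=h)$. By Stirling's formula this equals $e^{-j\mathcal I(h/j)}$ up to a factor polynomial in $j$, where
$$\mathcal I(p):=\tfrac{1+p}2\log(1+p)+\tfrac{1-p}2\log(1-p)\le p^2.$$
Moreover $\partial_j[j\mathcal I(h/j)]=-\sigma(h/j)$. So for even $h\le j\le j'\le2n^2$ with $j>0$,
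\begin{gather}
Q(j,h)\gtrsim1\quad\text{if }h^2\le j,\label{Q1}\\
e^{\sigma(h/j')(j'-j)}\lesssim\frac{Q(j',h)}{Q(j,h)}\lesssim e^{\sigma(h/j)(j'-j)}.\label{Q2}
\end{gather}
By \eqref{Z1} we also have $Z_{u,v}\gtrsim1$ inside a block.

\subsection{A bound on the relaxation time}

Two hulls are \emph{adjacent} if one is obtained from the other by removing an extreme even site. In particular a single site is adjacent to $\emptyset$. The next lemma says that, up to a factor $L^{o(1)}$, the only obstacles to relaxation are those seen by $W$.

\begin{lemma}\label{gap}
Suppose that there is a hull $J_*$ such that every hull $J$ is joined to $J_*$ by a chain of adjacent hulls along which $W\ge W(J)/\Gamma$. Then $\trel\lesssim\Gamma$.
\end{lemma}

\begin{proof}
Given a function $\phi$, let $\phi_1:=\nu(\phi\,|\,A)$ and $\phi_2:=\nu(\phi\,|\,J)$. We use twice that $\cE(\psi)\lesssim\nu(\psi^2)$ for every $\psi$.

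\emph{Step 1.} Given $A$, the pieces of the path between successive contacts or ends are independent. Each is uniform among the paths that stay at height at least $1$ in its interior. For the corner-flip dynamics of one piece, the drift of $\xi_x$ is $\Delta\xi_x+2\cdot\mathbf 1_{\{\xi_{x-1}=\xi_{x+1}=1\}}$, where $\Delta\xi_x=\xi_{x+1}+\xi_{x-1}-2\xi_x$. The indicator is a decreasing function of the path. So the sine-weighted area between two ordered copies contracts in mean, at least at the rate of the first Dirichlet eigenvalue of $-\Delta$. As in \cite{Wil}, the spectral gap is then at least $c(b-a)^{-2}$. By tensorization, $\nu((\phi-\phi_1)^2)\lesssim\cE(\phi)$, and hence $\cE(\phi_1)\lesssim\cE(\phi)$. Note that
\begin{equation}\label{E1}
\cE(\phi_1)=\sum_A\sum_{x\in A}\nu(A)\frac2{1+\gl_x}\big(\phi_1(A)-\phi_1(A\setminus\{x\})\big)^2.
\end{equation}

\emph{Step 2.} Fix $J=[u,v]$, and let $\nu_J$ be the law of $A$ given $J$. Take two contact sets $A,A'$ with hull $J$. For even $x\in(u,v]$, let $(A_x,A'_x)$ be obtained by exchanging their parts in $[u,x)$. Then $A_{u+2}=A$ and $A_v=A'$, and $A_x$ and $A_{x+2}$ differ at most at $x$. For fixed $x$ the exchange is a bijection on pairs. It modifies only the two gaps that straddle $x-1$, and $1\lesssim K\le1$ in a block. So
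$$\nu_J(A)\nu_J(A')\lesssim\nu_J(A_x)\nu_J(A'_x).$$
Adding or removing one contact also changes $\nu_J$ by a factor $\lesssim1$. We expand $\phi_1(A)-\phi_1(A')$ along the path $(A_x)$, apply the Cauchy--Schwarz inequality and compare with \eqref{E1}. This gives $\nu((\phi_1-\phi_2)^2)\lesssim\cE(\phi_1)$, and hence $\cE(\phi_2)\lesssim\cE(\phi)$.

\emph{Step 3.} By \eqref{Z2}, given $J=[u,v]$ with $u<v$, each of the sites $u+2$ and $v-2$ is a contact with probability $\gtrsim1$. So the equilibrium flux between two adjacent hulls is $\gtrsim$ the probability of the longer one. There are $\lesssim1$ hulls. Using the given chains and the Cauchy--Schwarz inequality,
$$\mathrm{Var}_\nu(\phi_2)\le\sum_J\nu(J)\big(\phi_2(J)-\phi_2(J_*)\big)^2\lesssim\Gamma\,\cE(\phi_2).$$
Adding the three bounds gives $\mathrm{Var}_\nu(\phi)\lesssim\Gamma\,\cE(\phi)$.
\end{proof}

Since $\log(1/\min_\xi\nu(\xi))\lesssim1$, the distance to equilibrium is negligible after a time $\lesssim\trel$, from any initial condition.

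\subsection{Three kinds of blocks}

Let $s$ be an even site with $|s|\le L$, let $p\in(0,1)$, and set $h:=2\lfloor pn/2\rfloor$.
\begin{itemize}
\item In a \emph{flat block}, $h_a,h_b\in\{0,m\}$. The set $I$ consists of all even sites of $(a,b)$ at distance at least $n$ from each end of height $m$.
\item In the \emph{upper block} $U(s,p)$, we take $a=s-n^2$, $b=s+n$, $h_a=m$, $h_b=h$ and $I=[a+n,s]\cap2\bbZ$.
\item In the \emph{lower block} $D(s,p)$, we take $a=s-m^4$, $b=s+n$, $h_a=0$, $h_b=h$ and $I=(a,b-h]\cap2\bbZ$.
\end{itemize}
In a lower block, no possible contact is forbidden. We call a configuration \emph{low} if its first and last contacts are within $m/2$ of $\min I$ and $\max I$, and successive contacts are at most $m$ apart. A low configuration satisfies $\xi\le m/2$ on $[\min I,\max I]$.

\begin{lemma}\label{blocks}
In the statements below, maxima are over $a\le u\le v\le b$, and the properties of $\xi$ hold up to negligible $\nu$-probability.
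\begin{enumerate}[(i)]
\item If $F(0)>0$, then in a flat block $\trel\lesssim1$ and $\xi$ is low.
\item If $p<d_-$, then in $U(s,p)$ we have $\trel\lesssim\max1/R^{\sigma(p)}_{u,v}$ and $\xi$ is low.
\item If $p>d_+$ and $F(1/2)<\sigma<\sigma(p)$, then in $D(s,p)$ we have $\trel\lesssim\max R^\sigma_{u,v}$ and $\xi_s\ge3k$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (i) and (ii) together, with $\sigma=0$ and $\sigma=\sigma(p)$ respectively. In $U(s,p)$ we have $h/(b-v)\le p$ for all $v\in I$. So \eqref{W}--\eqref{Q2} and \eqref{Z2} give, for $[u,v]\subset[u',v']$,
\begin{equation}\label{ratio}
\frac{W([u',v'])}{W([u,v])}\gtrsim Z_{u',u}\,R^\sigma_{v,v'}\gtrsim R^\sigma_{v,v'}.
\end{equation}
By \eqref{Q1} we also have $W(\{\min I\})\gtrsim1\ge W(\emptyset)$. We apply Lemma \ref{gap} with $J_*=[\min I,\max I]$ and with increasing chains, the one from $\emptyset$ passing through $\{\min I\}$. This gives the bounds on $\trel$.

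Now pick $\sigma'\in(\sigma,F(-1/2))$. By Lemma \ref{env}(ii), $Z_{u,v}\ge L^{-2}e^{\sigma'(v-u)}$ for all $u\le v$ in $[-2L,2L]$. With \eqref{ratio}, this shows that the hull is non-empty and has its ends within $m/2$ of those of $J_*$, up to negligible probability. Given that $u<v$ are contacts, the probability that there is none in between is
\begin{equation}\label{longgap}
K(v-u)\gl_v/Z_{u,v}\le\Lambda_LL^2e^{-\sigma'(v-u)}.
\end{equation}
This is negligible for $v-u>m$.

For (iii), note that $\sigma(h/(b-a))\ge\sigma$ for large $L$. By \eqref{W}, \eqref{Q2} and \eqref{Z2}, for $u\le v'\le v$,
$$\frac{W([u,v])}{W([u,v'])}\lesssim R^\sigma_{v',v},\qquad\frac{W([u,v])}{W(\emptyset)}\lesssim R^\sigma_{a,v}.$$
We apply Lemma \ref{gap} with $J_*=\emptyset$, shrinking each hull from the right. Lemma \ref{env}(i), used with a slightly smaller $\sigma$, gives $R^\sigma_{a,v}\le L^2e^{-c(v-a)}$. So the last zero $v$ of the path is at most $a+m$, up to negligible probability.

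Given such a $v$, the path on $[v,b]$ is a uniform bridge from $0$ to $h$, conditioned on an event of probability $h/(b-v)\ge p/2$. Without the conditioning, $\xi_s$ is a sum of at least $m^4/2$ steps drawn without replacement, each with mean at least $p/2$. Hoeffding's inequality gives $\xi_s\ge pm^4/8\ge3k$ up to negligible probability.
\end{proof}

\subsection{Traps}

\begin{lemma}\label{traps}
Let $p\in(0,1)$ and let $\cJ\subset(-1,1)$ be an open interval. In each case below, there are an even site $s\in L\cJ$ and an initial law for the block dynamics $\xi$ such that, with probability tending to one, the stated property holds at all times $t\le L^2\log L$.
\begin{enumerate}[(i)]
\item If $p<d_+$: in $U(s,p)$, the configuration $\xi$ is low.
\item If $p>d_-$: in $D(s,p)$, we have $\xi_s\ge3k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $y\in I$, let $G_y$ be the total weight of the allowed paths from $(a,h_a)$ to $(y,0)$, including the factor $\gl_y$. Let $\mathcal B_y$ be the event that there is exactly one contact in $[y,b)$. If this contact is at $w$, moving it to $y$ changes the weight of the part on its left by a factor $\lesssim1$. So $\mathcal B_y$ has weight
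\begin{equation}\label{bottle}
\lesssim G_y\max_{w\in I,\,w\ge y}Q(b-w,h).
\end{equation}

In case (i), Lemma \ref{env}(iii) gives $y<s$ in $L\cJ$ with $s-y\le C\log L$ and $R^{\sigma(p)}_{y,s}\ge L^{2+\gep}$. Let $\cT$ be the event that there is a contact in $[y,b)$. Its weight is at least $G_yZ_{y,s}Q(n,h)$. By \eqref{bottle} and \eqref{Q2},
$$\nu(\mathcal B_y)/\nu(\cT)\lesssim1/R^{\sigma(p)}_{y,s}\le L^{-2-\gep}.$$

In case (ii), fix $\sigma\in(F(-1/2),\sigma(p))$. Lemma \ref{env}(iv), applied in a smaller interval, gives $a<y$ with $y-a\le C\log L$, $R^\sigma_{a,y}\le L^{-2-\gep}$ and $s:=a+m^4\in L\cJ$. Let $\cT$ be the event that there is no contact in $[y,b)$. Its weight is at least $Q(b-a,h)$, and $G_y=Z_{a,y}$. By \eqref{bottle} and \eqref{Q2},
$$\nu(\mathcal B_y)/\nu(\cT)\lesssim R^\sigma_{a,y}\le L^{-2-\gep}.$$

In both cases we start from $\nu(\cdot\,|\,\cT)$. This law is stationary for the dynamics in which jumps out of $\cT$ are suppressed. By reversibility, the equilibrium flux out of $\cT$ is at most $2\nu(\mathcal B_y)$. So the expected number of suppressed jumps before time $L^2\log L$ tends to zero.

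It remains to see that the stated property fails with negligible probability under $\nu(\cdot\,|\,\cT)$, since a union bound over the clock rings then concludes. In case (i) the last contact is within $C\log L$ of $s$. Conditionally on it, \eqref{ratio} with $v=v'$ and \eqref{longgap} control the first contact and the gaps. Here we use that $F(-1/2)>0$, which follows from $d_+>0$ by Proposition \ref{window}. In case (ii) the last zero is at most $a+m$, and the end of the previous proof applies.
\end{proof}

\section{From blocks to macroscopic barriers}\label{secbar}

\subsection{Local rules}

We now list everything that we use about the trajectory $\eta$. Let $X$ be the continuous-time walk on $\bbZ$ with generator $\Delta$ started at $0$, and let $E$ denote expectation with respect to $X$ only.

\begin{proposition}\label{rules}
Let $p\in(0,1)$ and let $\cJ\subset(-1,1)$ be an open interval. For any initial conditions, with probability tending to one, the following statements hold for all times in $[0,L^2\log L]$. The site $s$ is always even.
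\begin{itemize}
\item[(B)] Let $B\in[m,L]$ be an integer, let $T\le B^2/8$, and set $\zeta:=T\wedge\inf\{t':|X_{t'}|=B\}$. If $\eta\ge3$ on $[x-B,x+B]\times[t-T,t)$, then
$$\big|\eta(x,t)-E[\eta(x+X_\zeta,t-\zeta)]\big|\le\sqrt B\log L.$$
\item[(U)] Suppose that $p<d_-$ and $|s|\le L$. If $\eta(s-n^2,\cdot)\le m$ and $\eta(s+n,\cdot)\le pn$ on $[t-\tau_s,t)$, then $\eta(s,t)\le m/2$.
\item[(D)] Suppose that $p>d_+$ and $|s|\le L-n$. If $\eta(s+n,\cdot)\ge pn$ on $[t-\tau_s,t)$, then $\eta(s,t)\ge3k$.
\item[(U$^*$)] Suppose that $p<d_+$. There is $s\in L\cJ$ with the following property. If $t>t'+L$, if $\eta(s-n^2,\cdot)\le m$ and $\eta(s+n,\cdot)\le pn$ on $[t',t)$, and if $\eta(s+n,\cdot)\le m$ on $[t',t'+L]$, then $\eta(\cdot,t)\le m/2$ on $[s-2n,s]$.
\item[(D$^*$)] Suppose that $p>d_-$. There is $s\in L\cJ$ with the following property. If $\eta(s,t')\ge3n$ and $\eta(s+n,\cdot)\ge pn$ on $[t',t)$, then $\eta(s,t)\ge3k$.
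\end{itemize}
In {\rm(U)} and {\rm(D)}, the times $\tau_s$ depend only on $L$, $p$ and the environment, and $\sum_s\tau_s=o(L^2)$.
\end{proposition}

\begin{proof}
(B) Let $M_y$ be the martingale part of $\eta(y,\cdot)$. Let $q_t(y)$ be the probability that $x+X_t=y$ and that $|X|<B$ up to time $t$. The drift of $\eta_y$ is $\Delta\eta_y$ whenever $\eta_y\ge3$. By Duhamel's formula, under the hypothesis of (B) the difference to be bounded equals
$$\sum_y\int_{t-T}^tq_{t-t'}(y)\,dM_y(t').$$
Whether or not the hypothesis holds, this integral is the final value of a martingale with jumps at most $2$. Its bracket is at most $8\int_0^T\max_yq_{t'}(y)\,dt'\le CB$. By Freedman's inequality \cite{Fre}, its absolute value exceeds $\frac12\sqrt B\log L$ with probability at most $2e^{-c(\log L)^2}$.

We take a union bound over $x$, $B$ and $t,T\in L^{-10}\bbZ$. Up to negligible probability, the clocks in $[-L,L]$ ring at most $L^4$ times in all, and at most $\log L$ times in any interval of length $L^{-10}$. Rounding $t$ and $T$ then changes the integral by $O(\log L)$.

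(U) Let $\tau_s-1$ be a time $\lesssim\trel$ after which the dynamics in $U(s,p)$ is at negligible distance from equilibrium. Each pair $(u,v)$ lies in $\lesssim1$ blocks. So Lemmata \ref{blocks}(ii) and \ref{env}(ii) give $\sum_s\tau_s\lesssim L^{2-\gep}$.

For each $s$ and each integer $j\le L^2\log L$, start the block dynamics at time $j$ from its highest configuration. Up to negligible probability it is low throughout $[j+\tau_s-1,j+\tau_s]$. Under the hypothesis of (U), the copy with $j=\lceil t-\tau_s\rceil$ dominates $\eta$ inside the block at time $t$.

(D) The proof is the same, with the lowest configuration of $D(s,p)$ and Lemmata \ref{blocks}(iii) and \ref{env}(i).

(U$^*$) Take $s$ and $\xi$ from Lemma \ref{traps}(i). Consider the flat block on $[s-n^2,s+n]$ with both heights equal to $m$. It has the same set $I$ as $U(s,p)$. For each integer $j$, start its dynamics at time $j$ from the highest and from the lowest configuration. The two copies are ordered. By Lemma \ref{blocks}(i), they coincide at time $j+L-1$ up to negligible probability.

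Take $j=\lceil t'\rceil$. Up to time $j+L-1$, the upper copy dominates $\eta$ and the lower copy is dominated by $\xi$. So $\eta\le\xi$ on the block at that time, and this order persists until time $t$.

(D$^*$) Take $s$ and $\xi$ from Lemma \ref{traps}(ii). At time $t'$ we have $\eta\ge2n\ge\xi$ on the block, and this order persists until time $t$.
\end{proof}

In (B), Kolmogorov's inequality gives $P(\zeta<T)\le1/4$, and so $E[\zeta]\ge3T/4$. Rule (B) also implies that, for integers $B\in[m,L]$,
\begin{equation}\label{holder}
|\eta(x,t)-\eta(x,t')|\le11B\quad\text{whenever }|t-t'|\le B^2/8.
\end{equation}
To see this, suppose first that $\eta(x,t')\ge6B$. Let $t$ be the first later time at which $\eta(x,\cdot)$ has moved by more than $4B$, and suppose that $t-t'\le B^2/8$. Then (B) applies with $T=t-t'$. The values of $\eta$ differ from $\eta(x,t')$ by at most $B$ on the bottom of the box and by at most $5B$ on its sides. So the displacement is at most $B+4B/4+\sqrt B\log L\le3B$, a contradiction. If $\eta(x,t')<6B$, we apply this argument from the first time at which the height reaches $6B$.

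\subsection{Reduction to a deterministic statement}\label{secred}

Convergence in probability can be checked along subsequences. Consider the statements of Proposition \ref{rules} for rational $p$ and $\cJ$, together with their mirror images. From any sequence of values of $L$, we can extract a subsequence along which each of these statements has summable failure probabilities. Almost surely, each of them then holds for all large $L$ in the subsequence. We fix such a realization, and from here on the argument is deterministic.

By \eqref{holder} and the Arzel\`a--Ascoli theorem, $\bar\eta^L$ converges locally uniformly along a further subsequence. The limit $f$ is non-negative, $1$-Lipschitz in $x$ and $\frac12$-H\"older in $t$. It vanishes for $|x|\ge1$, and $f(\cdot,0)=f_0$. Passing to the limit in (B) shows that $f$ has the Brownian mean value property for all small boxes in $\{f>0\}$. It is therefore a viscosity solution of the heat equation on this set, and hence caloric there. Our task is to identify $f$.

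We say that a set $\mathcal S\subset\bbR\times[0,\infty)$ is \emph{pinned} if, for all large $L$ in the subsequence, $\eta(x,t)\le m$ whenever $(x/L,t/L^2)\in\mathcal S$. In particular $f$ vanishes on a pinned set of the kind considered below.

\subsection{The two barriers}

In the next two lemmata, $0\le t_1<t_2$, $0<\rho\le1$, and
$$\gamma(t):=x_1+V(t-t_1),\qquad z:=x-\gamma(t).$$

\begin{lemma}\label{upper}
Suppose either that $0<p<d_-$ and $V>0$, or that $0<p<d_+$, $V=0$ and $x_1\in(-1,1)$. There is $c(p)\in(0,1/2)$ such that the following holds when $V\rho\le c(p)$. Assume that
\begin{enumerate}[(a)]
\item $f\le pz$ for $\rho\le z\le2\rho$ and $t_1\le t\le t_2$;
\item $f\le pz$ for $0\le z\le2\rho$ and $t_1\le t\le t_1+\rho^2$, and for some $\delta>0$ the set $\{z\le\delta,\ t_1\le t\le t_1+\rho^2\}$ is pinned.
\end{enumerate}
Then $\{z\le0,\ t_1\le t\le t_2\}$ is pinned.
\end{lemma}

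\begin{proof}
Choose $p<p_0<p_1$, with $p_1$ rational and below $d_-$ (respectively $d_+$). Let $c(p):=(p_0-p)/8$ and
$$g(w):=m+p_0w_++w_+^{3/4}-Vw_+^2/L.$$
For $w\le2\rho L$ this function is non-decreasing and at least $m+\frac{p+p_0}2w_+$. It is $1$-Lipschitz on $[k/2,2\rho L]$. We may assume that $\delta\le\rho$, and we fix $\delta'>0$ much smaller than $\delta$. In this proof, $(x,t)$ denotes a microscopic point and $z$ stands for $x/L-\gamma(t/L^2)$.

We define a right-continuous front $S(t)\in2\bbZ$ for $t\in[t_1L^2,t_2L^2]$.
\begin{itemize}
\item If $V>0$, it starts within distance $2$ of $(x_1+\delta'/2)L$. It stays at each position $y$ for a time $2L/V+\tau_{y+2k}$ and then jumps to $y+2$. The $\tau_s$ are those of (U) for $p_1$, with $\tau_s:=0$ for $|s|>L$.
\item If $V=0$, we take the site $s$ given by (U$^*$) for $p_1$ and a rational interval $\cJ$ with closure in $(x_1,x_1+\delta')\cap(-1,1)$. We set $S\equiv s-k$.
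\end{itemize}
The pauses add up to $o(L^2)$. So in both cases
\begin{equation}\label{front}
0\le S(t)/L-\gamma(t/L^2)\le\delta',\qquad|S(t)-S(t')|\le|V|\,|t-t'|/L+2.
\end{equation}

We claim that $\eta(x,t)\le g(x-S(t))$ whenever $z\le2\rho$, which proves the lemma. By (a), (b) and the choice of $\delta'$, for large $L$ the inequality holds when $\rho\le z\le2\rho$, and also when $t\le(t_1+\rho^2)L^2$. Suppose that it fails. Let $t$ be the first time at which it does, let $x\in(-L,L)$ be a site where it fails, and put $w:=x-S(t)\le\rho L$.

\emph{Case 1: $w>k$.} Let $B:=\lfloor pw/20\rfloor$ and $T:=B^2/8$. The box $[x-B,x+B]\times[t-T,t)$ lies in the region where the inequality holds. Since $\eta(x,t)\ge20B$, \eqref{holder} shows that $\eta\ge3$ in the box. By (B) and \eqref{front},
$$\eta(x,t)\le E[g(w+X_\zeta)]+VT/L+2+\sqrt B\log L.$$
On $[w-B,w+B]$ we have $g''\le-\frac3{16}(2w)^{-5/4}-2V/L$. Dynkin's formula and $E[\zeta]\ge3T/4$ give
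$$\eta(x,t)\le g(w)-c'w^{3/4}+2+\sqrt w\log L.$$
As $w>k\ge(\log L)^6$, the right-hand side is smaller than $g(w)$, a contradiction.

\emph{Case 2: $w\le k$ and $V>0$.} Let $s\in\{x,x+1\}$ be even. Then $S(t)>s-2k$. The front either started to the right of $s-2k$ or paused there for a time $\tau_s$. So $S\ge s-2k$ on $[t-\tau_s,t]$. On $[t-\tau_s,t)$ we thus have
$$\eta(s-n^2,\cdot)\le m,\qquad\eta(s+n,\cdot)\le g(n+2k)\le p_1n.$$
Rule (U) gives $\eta(x,t)\le m/2+1\le g(w)$, a contradiction.

\emph{Case 3: $w\le k$ and $V=0$.} Now $x\le s$, where $s=S+k$. If $x\ge s-2n$, we apply (U$^*$) with $t'=t_1L^2$. Its last hypothesis holds by (b), and the others hold as in Case 2. If $x<s-2n$, let $s'\in\{x,x+1\}$ be even. Then $s'+n\le S$, so $\eta\le m$ at $s'-n^2$ and $s'+n$ before time $t$. We apply (U) at $s'$ with any rational slope in $(0,d_-)$. Either way $\eta(x,t)\le m$, a contradiction.
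\end{proof}

\begin{lemma}\label{lower}
Suppose either that $d_+<p<1$ and $V<0$, or that $d_-<p<1$ and $V=0$. Suppose also that $\gamma([t_1,t_2])\subset(-1,1)$. There is $c(p)\in(0,1/2)$ such that the following holds when $|V|\rho\le c(p)$. Assume that
\begin{enumerate}[(a)]
\item $f\ge pz$ for $\rho\le z\le2\rho$ and $t_1\le t\le t_2$;
\item $f>pz$ for $0\le z\le2\rho$ and $t_1\le t\le t_1+\rho^2$.
\end{enumerate}
Then $f>0$ for $0<z\le2\rho$ and $t_1\le t\le t_2$.
\end{lemma}

\begin{proof}
Choose $p_1<p_0<p$, with $p_1$ rational and above $d_+$ (respectively $d_-$). Let $c(p):=(p-p_0)/8$ and
$$g(w):=p_0w_+-w_+^{3/4}+|V|w_+^2/L.$$
For $w\le2\rho L$ we have $g(w)\le\frac{p+p_0}2w_+$. On $[k/2,2\rho L]$, the function $g$ is increasing, $1$-Lipschitz and at least $p_1w$.

Fix a small $\delta'>0$. If $V<0$, the front starts within distance $2$ of $(x_1+\delta'/2)L$. It stays at each even $y$ for a time $2L/|V|+\tau_y$, with $\tau_y$ from (D), and then jumps to $y-2$. If $V=0$, we set $S\equiv s$, with $s$ given by (D$^*$) for $p_1$ and a rational interval $\cJ\subset(x_1,x_1+\delta')$. In both cases \eqref{front} holds.

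We claim that $\eta(x,t)\ge g(x-S(t))$ whenever $z\le2\rho$. This gives $f\ge p_0(z-\delta')$ for arbitrarily small $\delta'$, which proves the lemma. By (a) and (b), a first failure $(x,t)$ must have $t>(t_1+\rho^2)L^2$ and $0<w:=x-S(t)\le\rho L$.

Suppose that $w>k$, and take the same box as in Case 1 above. In this box the distance to the front is at least $w/2$, so $\eta\ge p_1w/2\ge3$ there. The same computation, with the signs reversed, gives
$$\eta(x,t)\ge g(w)+c'w^{3/4}-2-\sqrt w\log L>g(w).$$

Suppose that $w\le k$ and $V<0$, and let $s\in\{x,x+1\}$ be even. Since $S(t)<s$, we have $S\le s$ on $[t-\tau_s,t]$. Hence $\eta(s+n,\cdot)\ge g(n)\ge p_1n$ on $[t-\tau_s,t)$, and (D) gives $\eta(s,t)\ge3k$. If $w\le k$ and $V=0$, we get the same bound at $s=S$ from (D$^*$) with $t'=t_1L^2$, using (b). Either way $\eta(x,t)\ge2k>g(w)$, a contradiction.
\end{proof}

\section{Proof of Theorems \ref{wellposed} and \ref{main}}\label{secmain}

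Let $f$ be a limit point as in Section \ref{secred}. Each statement below has a mirror image, proved in the same way. By ``before $(x_0,t_0)$'' we mean at all points $(x,t)$ close enough to $(x_0,t_0)$ with $t\le t_0$.

\subsection{Touching from below, and the case $F(0)=0$}

\begin{lemma}\label{wedgebelow}
Let $x_0\in(-1,1)$, $t_0>0$ and $f(x_0,t_0)=0$. Suppose that $f\ge p(x-x_0-V(t-t_0))$ before $(x_0,t_0)$. Then $p\le d_+$. If $V>0$, then $p\le d_-$.
\end{lemma}

\begin{proof}
Otherwise we can find $p'<p$ and $V'<V$ that satisfy the first assumption of Lemma \ref{lower}. Set $\gamma(t):=x_0-\kappa+V'(t-t_0)$ and $z:=x-\gamma(t)$. The hypothesis reads
$$f\ge p\big(z-\kappa+(V-V')(t_0-t)\big).$$
Choose $t_1<t_0$ close to $t_0$, then a small $\rho$ with $\rho^2<(t_0-t_1)/2$, and finally a small $\kappa>0$. Conditions (a) and (b) of Lemma \ref{lower} hold for $p'$ with $t_2=t_0$. So $f(x_0,t_0)>0$, a contradiction.
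\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
If $f_0\equiv0$, then $f\equiv0$ because $f$ is a subsolution. Otherwise it is enough to show that $f>0$ on $(-1,1)\times(0,\infty)$.

Suppose that $f$ vanishes at a point of this set. Join that point by a segment $x=\gamma(t)$, of speed $V$, to a point $(x_1,0)$ with $f_0(x_1)>0$. Write $z=x-\gamma(t)$. Take $\rho$ so small that the tube $\{|z|\le\rho\}$ around the segment lies in $\{|x|<1\}$ and $f_0>0$ on its base. Let $t_0>0$ be the first time at which $f$ vanishes in the tube.

We compare $f$ with a small multiple of the caloric function
$$e^{-Vz/2-(V^2/4+\pi^2/4\rho^2)t}\cos(\pi z/2\rho).$$
This shows that $f\ge c(\rho-|z|)$ in the tube for $t\le t_0$, with $c>0$. So the zero at time $t_0$ lies on a side of the tube. Lemma \ref{wedgebelow} or its mirror image gives $c\le d_+$. But $d_+=0$ by Proposition \ref{window}.
\end{proof}

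\subsection{The pinned region}

From now on $F(0)>0$ and $f_0$ is admissible. We first show that a thin film collapses quickly.

\begin{lemma}\label{film}
There are $\gep_0,C>0$ such that the following holds for $0<\gep\le\gep_0$ and $y\in[-1,2]$. If $f\le\gep$ on $(-\infty,y]\times[t_1,t_2]$, then $(-\infty,y-C\gep]\times[t_1+C\gep,t_2]$ is pinned.
\end{lemma}

\begin{proof}
We use Lemma \ref{upper} with $p=d_-/2$, $\rho=\gep/p$, $V=c(p)/\rho$ and $\gamma(t)=-3+V(t-t')$, for some starting time $t'\in[t_1,t_2]$. For small $\gep$, condition (b) concerns only points with $x<-1$, so it holds trivially. Condition (a) holds as long as $\gamma(t)\le y-2\rho$ and $t\le t_2$. During that time, the region $\{x\le\gamma(t)\}$ is pinned.

For each $t\in[t_1+5/V,t_2]$, one of the finitely many times $t'=t_1+j\rho/V$, $j\ge0$, gives $\gamma(t)\in[y-3\rho,y-2\rho]$. This proves the lemma.
\end{proof}

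By Lemma \ref{level}, the set $\{f(\cdot,t)>0\}$ is an interval $(l(t),r(t))$. Since $f$ is a subsolution, there is $T^*>0$ such that this interval is non-empty exactly for $t<T^*$. Also $f$ is bounded by the Dirichlet heat flow of $f_0$, which tends to $0$. So Lemma \ref{film} with $y=2$ gives $T^*<\infty$.

\begin{lemma}\label{cont}
The function $l$ is continuous on $[0,T^*)$. For $\delta>0$ and $0<t_1\le t_2<T^*$, the set $\{x\le l(t)-\delta,\ t_1\le t\le t_2\}$ is pinned.
\end{lemma}

\begin{proof}
The function $l$ is upper semicontinuous because $f$ is continuous. Let $t'<t<T^*$. Since $f$ is a subsolution bounded by $1$, we have
$$f\le\gep:=e^{-\delta^2/4(t-t')}\quad\text{on }(-\infty,l(t')-\delta]\times[t',t].$$
If $t-t'$ is smaller than a constant depending only on $\delta$, then $\gep\le\gep_0$ and $C\gep<\min(\delta,t-t')$. Lemma \ref{film} then gives $l(t)\ge l(t')-2\delta$. It follows that $l$ is right-continuous and has left limits, with $l(t-)\le l(t)$.

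Suppose that $l(t-)<y<l(t)$, and take $y'\in(l(t),r(t))$. Then $f$ is positive on $[y,y']$ at all times slightly before $t$. By the strong minimum principle, $f(l(t),t)>0$, which is false. So $l$ is continuous.

For the second claim, we cover the set by finitely many half-strips to which Lemma \ref{film} applies with arbitrarily small $\gep$.
\end{proof}

\subsection{Touching from above, and the boundary conditions}

\begin{lemma}\label{wedgeabove}
Let $0<t_0<T^*$, $x_0=l(t_0)$ and $p>0$. Suppose that $f\le p(x-x_0-V(t-t_0))_+$ before $(x_0,t_0)$. Then $p\ge d_-$. If $V<0$, then $p\ge d_+$.
\end{lemma}

\begin{proof}
Otherwise we can find $p'>p$ and $V'>V$ that satisfy the first assumption of Lemma \ref{upper}. Set $\gamma(t):=x_0+\kappa+V'(t-t_0)$ and $z:=x-\gamma(t)$. The hypothesis reads
$$f\le p\big(z+\kappa-(V'-V)(t_0-t)\big)_+.$$
As $l$ is continuous, it also implies that $l(t)\ge x_0+V(t-t_0)$ for $t\le t_0$ close to $t_0$.

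Choose $t_1$, $\rho$ and $\kappa$ as in the proof of Lemma \ref{wedgebelow}. Then $l(t)\ge\gamma(t)+2\delta$ on $[t_1,t_1+\rho^2]$ for some $\delta>0$. With Lemma \ref{cont}, we see that conditions (a) and (b) of Lemma \ref{upper} hold for $p'$ with $t_2=t_0$. So $f(\cdot,t_0)$ vanishes on $(-\infty,x_0+\kappa]$, which contradicts $x_0=l(t_0)$.
\end{proof}

We can now check \eqref{sub} and \eqref{super} at a time $t_0\in(0,T^*)$. For $V\in\bbR$, set
$$\phi(z,t):=f(l(t_0)+Vt+z,\ t_0+t)\qquad(t\le0).$$
Let $\psi(z):=(1-e^{-Vz})/V$, with $\psi(z):=z$ if $V=0$. This is a stationary solution of $\partial_t\phi=\phi_{zz}+V\phi_z$.

Suppose that $\underline l'(t_0)>V$ and $\overline p(t_0)>p\ge0$. Near the origin, $\phi$ solves this equation in $\{z>0\}$. Lemma \ref{slope} gives $\phi\ge pz$ near the origin. If $l(t_0)>-1$, Lemma \ref{wedgebelow} gives $p\le d_+$, and $p\le d_-$ if $V>0$. This proves \eqref{super}.

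Suppose that $\overline l'(t_0)<V$ and $\underline p(t_0)<p'<p$. Near the origin, $\phi$ is a subsolution with $\phi\le z_+$. So $2\psi-\phi$ is a non-negative supersolution for small $z\ge0$. Lemma \ref{slope} gives $2\psi-\phi\ge(2-p')z$, and hence $\phi\le pz_+$ near the origin. Lemma \ref{wedgeabove} gives $p\ge d_-$, and $p\ge d_+$ if $V<0$. This proves \eqref{sub}.

Thus every limit point is a solution of \eqref{fbp} with finite extinction time. Every admissible $f_0$ is a limit of rescaled paths of $\Omega_L$, so a solution exists. It is unique by Section \ref{secuniq}. This proves Theorem \ref{wellposed}. It also shows that all limit points coincide, which proves Theorem \ref{main}(i). \qed

\section{Proof of Theorem \ref{cutoff}}\label{seccut}

Let $\eta^{\max}$ and $\eta^{\min}$ be the dynamics started from the highest and the lowest path. The scaling limit $f$ of $\eta^{\max}$ has initial condition $1-|x|$. Let $T^*$ be its extinction time.

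\subsection{Computing the extinction time}

We use the following result of Lacoin \cite[Section 2.5]{Lac}. Let $u_0$ be $1$-Lipschitz, smooth and positive on an interval, with slopes $1$ and $-1$ at its left and right ends. Then the heat equation with two free boundaries, on which the value is $0$ and the slopes are $\pm1$, has a classical solution starting from $u_0$. The boundaries are smooth for positive times and move inwards. They meet at time $\frac12\int u_0$.

Let $\tilde f$ be the Dirichlet heat flow of $1-|x|$ on $[-1,1]$. It is concave in $x$, and $\tilde f_x(-1,t)$ decreases continuously from $1$ to $0$. Let $t_1$ be the time at which this slope equals $d_-$. Follow $\tilde f$ until time $t_1$, and then follow $d_-$ times Lacoin's solution with $u_0=\tilde f(\cdot,t_1)/d_-$. The resulting function satisfies Definition \ref{defsol}, so it equals $f$. Therefore
$$T^*=t_1+\frac{\mathcal A(t_1)}{2d_-},\quad\text{where}\quad\mathcal A(t):=\int_{-1}^1\tilde f(x,t)\,dx=\frac{32}{\pi^3}\sum_{j\ge0}\frac{(-1)^j}{(2j+1)^3}e^{-(2j+1)^2\pi^2t/4}.$$
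Since $\mathcal A'(t)=-2\tilde f_x(-1,t)$, the time $t_1$ minimizes $t+\mathcal A(t)/2d_-$. So $T^*$ is the right-hand side of \eqref{tstar}.

\subsection{The lower bound}

The estimate \eqref{longgap} also holds for $\pi_L$. So under $\pi_L$ the path stays below $m$ with probability tending to one. For $t<T^*$, Theorem \ref{main} shows that $\eta^{\max}(\cdot,tL^2)$ reaches a height of order $L$ with probability tending to one. Its total variation distance from $\pi_L$ therefore tends to one.

\subsection{The upper bound}

Fix $\delta>0$ and let $t:=(T^*+\delta)L^2$. Let $\mathcal G$ be the event that $\eta^{\max}\le m$ everywhere during $[t-L,t]$. By Lemma \ref{film} with $y=2$ and the subsequence argument of Section \ref{secred}, the probability of $\mathcal G$ tends to one. By monotonicity, it is enough to show that, for each site $x\in(-L,L)$, the event
$$\mathcal G\cap\{\eta^{\max}(x,t)\ne\eta^{\min}(x,t)\}$$
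has negligible probability.

Let $s\in\{x,x+1\}$ be even, and let $[a,b]:=[s-2n,s+2n]\cap[-L,L]$. Consider two flat blocks on $[a,b]$. The first has height $0$ at an end equal to $\pm L$, and height $m$ at any other end. The second has height $0$ at both ends. Call their equilibrium measures $\nu^+$ and $\nu^-$. At time $t-L$, start the dynamics $\xi^+$ of the first block from its highest configuration, and the dynamics $\xi^-$ of the second from its lowest.

We always have $\xi^-\le\xi^+$, and on $\mathcal G$ we have $\xi^-\le\eta^{\min}\le\eta^{\max}\le\xi^+$ on $[a,b]$. So the probability to be bounded is at most the expectation of $\xi^+(x,t)-\xi^-(x,t)$. By Lemma \ref{blocks}(i), this equals $\nu^+(\xi_x)-\nu^-(\xi_x)$ up to a negligible error.

Under $\nu^+$, let $u$ and $v$ be the first and last zeros of the path in $[a,b]$, endpoints included. By Lemma \ref{blocks}(i), $u\le x\le v$ up to negligible probability. Given $(u,v)$, the path on $[u,v]$ has the same law as under $\nu^-(\cdot\,|\,\xi_u=\xi_v=0)$, which is stochastically dominated by $\nu^-$. Hence $\nu^+(\xi_x)-\nu^-(\xi_x)$ is negligible. \qed

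\appendix

\section{}

We first prove the proposition on the two slopes.

\begin{proof}[Proof of Proposition \ref{window}]
Since $F$ is finite and non-decreasing, $d_-\le d_0\le d_+<1$. Three points remain.

\emph{If $F(1/2)>0$, then $F(0)>0$.} This is a version of the rare stretch argument of \cite{BG}. Apply Lemma \ref{env}(iii) with $\sigma=0$ in four disjoint subintervals of $(0,1)$. We use these four stretches and cross each of the five remaining intervals with a single excursion. Almost surely, this gives
$$Z_{0,L}\ge L^{8-15/2-o(1)}.$$
By \eqref{Z1} and Fatou's lemma, $\bbE\log Z_{0,L}>0$ for large $L$. Hence $F(0)>0$.

\emph{If $F(0)>0$, then $F(-1/2)>0$.} Choose $j$ with $\bbE\log Z_{0,j}>0$, and then $\theta\in(0,1/2)$ with $\bbE[Z_{0,j}^{-\theta}]<1$. By supermultiplicativity, $F(-\theta)>0$. The variable $Z':=Z_{0,N}/\gl_N$ is independent of $\gl_N$ and at least $K(N)$. So $\bbE[Z'^{-1/2}]\le K(N)^{\theta-1/2}\,\bbE[Z'^{-\theta}]$, which gives $F(-1/2)\ge2\theta F(-\theta)>0$.

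\emph{Strict inequalities.} Suppose that $F(0)>0$ and that $\gl_0$ is not constant. Let $\varphi$ be strictly increasing, with $|\varphi|\le1$ and $\bbE\varphi(\gl_0)=0$. For $|\delta|\le1/2$, let $\bbP_\delta$ be the i.i.d.\ law with density $1+\delta\varphi(\gl_x)$ at each site. Set $G(\delta):=\bbE_\delta\log Z_{0,N}$.

For even $x\in(0,N]$, write $Z_{0,N}=\alpha_x+\beta_x\gl_x$, where $\alpha_x\ge0$ and $\beta_x>0$ do not depend on $\gl_x$. Put $\rho_x:=\min(1,\beta_x/\alpha_x)$. For $y>y'>0$,
$$\log\frac{\alpha_x+\beta_xy}{\alpha_x+\beta_xy'}\ge\rho_x\,\frac{y-y'}{1+y}.$$
So the covariance of $\varphi(\gl_x)$ and $\log Z_{0,N}$, taken over $\gl_x$ under $\bbP$, is at least $c\rho_x$. Summing over $x$ gives $G'(\delta)\ge c\sum_x\bbE_\delta[\rho_x]$.

On the other hand, the equilibrium probability $\pi_x$ of a contact at $x$ is at most $\rho_x\max(1,\gl_x)$. Since relative entropy is non-negative, $\log Z_{0,N}\le\sum_x\pi_x\log_+\gl_x$. Hence $G(\delta)\le C\sum_x\bbE_\delta[\rho_x]$. We conclude that $G'\ge c'G$, with $c'>0$ independent of $N$, so that $e^{-c'\delta}G(\delta)$ is non-decreasing.

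Now let $\theta=\pm1/2$, and let $\delta$ have the sign of $\theta$. The relative entropy of $\bbP_\delta$ is at most $\delta^2$ per site. The entropy inequality gives
$$\log\bbE[Z_{0,N}^\theta]\ge\theta G(\delta)-N\delta^2\ge\theta e^{c'\delta}G(0)-N\delta^2.$$
Thus $\theta F(\theta)\ge\theta e^{c'\delta}F(0)-\delta^2$, which exceeds $\theta F(0)$ for small $|\delta|$. This means that $F(-1/2)<F(0)<F(1/2)$.
\end{proof}

The last lemma turns a slope at one time into a bound on a space-time neighborhood. It is a one-dimensional form of Caffarelli's lemma on linear behavior at regular boundary points, see \cite{CS}.

\begin{lemma}\label{slope}
Let $\phi\ge0$ be defined on $[0,\rho]\times[-\rho,0]$ and $\frac12$-H\"older in $t$, uniformly in $z$. Suppose that $\phi$ is a continuous supersolution of $\partial_t\phi=\phi_{zz}+V\phi_z$ for $z>0$. If $\limsup_{z\downarrow0}\phi(z,0)/z>p\ge0$, then $\phi\ge pz$ near $(0,0)$.
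\end{lemma}

\begin{proof}
Let $\psi(z)=(1-e^{-Vz})/V\sim z$ as in Section \ref{secmain}. Let $\beta\ge0$ be the supremum of the numbers $q$ such that $\phi\ge q\psi$ near the origin. It is enough to prove that $\beta>p$.

Suppose not. Then there are $\alpha>0$ and $z_j\downarrow0$ with $\phi(z_j,0)\ge(\beta+3\alpha)z_j$. By H\"older continuity, $\phi(z_j,t)\ge(\beta+2\alpha)z_j$ for $t\in[-cz_j^2,0]$, with $c>0$ independent of $j$.

Fix a small $\gep>0$. For large $j$, the function $\phi-(\beta-\gep)\psi$ is a non-negative supersolution on $[0,z_j]\times[-cz_j^2,0]$, and it is at least $\alpha z_j$ on the right side. Rescale this rectangle to $[0,1]\times[-c,0]$, so that the drift becomes $Vz_j\to0$. Hopf's lemma gives $\phi-(\beta-\gep)\psi\ge c'\psi$ near the origin, with $c'>0$ independent of $j$ and $\gep$. For $\gep<c'$ this contradicts the definition of $\beta$.
\end{proof}

\begin{thebibliography}{99}

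\bibitem{AD} G. Alberti and A. DeSimone, \emph{Wetting of rough surfaces: a homogenization approach}, Proc. R. Soc. A \textbf{461} (2005).

\bibitem{BS} G. Barles and P. E. Souganidis, \emph{Convergence of approximation schemes for fully nonlinear second order equations}, Asymptotic Anal. \textbf{4} (1991).

\bibitem{BG} T. Bodineau and G. Giacomin, \emph{On the localization transition of random copolymers near selective interfaces}, J. Stat. Phys. \textbf{117} (2004).

\bibitem{CLM} L. A. Caffarelli, K.-A. Lee and A. Mellet, \emph{Flame propagation in one-dimensional stationary ergodic media}, Math. Models Methods Appl. Sci. \textbf{17} (2007).

\bibitem{CM} L. A. Caffarelli and A. Mellet, \emph{Capillary drops: contact angle hysteresis and sticking drops}, Calc. Var. Partial Differential Equations \textbf{29} (2007).

\bibitem{CS} L. A. Caffarelli and S. Salsa, \emph{A geometric approach to free boundary problems}, Amer. Math. Soc., 2005.

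\bibitem{CV} L. A. Caffarelli and J. L. V\'azquez, \emph{A free-boundary problem for the heat equation arising in flame propagation}, Trans. Amer. Math. Soc. \textbf{347} (1995).

\bibitem{CMST} P. Caputo, F. Martinelli, F. Simenhaus and F. L. Toninelli, \emph{``Zero'' temperature stochastic 3D Ising model and dimer covering fluctuations: a first step towards interface mean curvature motion}, Comm. Pure Appl. Math. \textbf{64} (2011).

\bibitem{CMT} P. Caputo, F. Martinelli and F. L. Toninelli, \emph{On the approach to equilibrium for a polymer with adsorption and repulsion}, Electron. J. Probab. \textbf{13} (2008). arXiv:0709.2612.

\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. \textbf{27} (1992).

\bibitem{FKP} W. M. Feldman, I. C. Kim and N. Po\v z\'ar, \emph{An obstacle approach to rate independent droplet evolution}, preprint, 2024.

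\bibitem{Fre} D. A. Freedman, \emph{On tail probabilities for martingales}, Ann. Probab. \textbf{3} (1975).

\bibitem{Gia} G. Giacomin, \emph{Random polymer models}, Imperial College Press, 2007.

\bibitem{GT} G. Giacomin and F. L. Toninelli, \emph{The localized phase of disordered copolymers with adsorption}, ALEA \textbf{1} (2006).

\bibitem{JSTV} M. Jerrum, J.-B. Son, P. Tetali and E. Vigoda, \emph{Elementary bounds on Poincar\'e and log-Sobolev constants for decomposable Markov chains}, Ann. Appl. Probab. \textbf{14} (2004).

\bibitem{JdG} J.-F. Joanny and P.-G. de Gennes, \emph{A model for contact angle hysteresis}, J. Chem. Phys. \textbf{81} (1984).

\bibitem{KKS} H. Kesten, M. V. Kozlov and F. Spitzer, \emph{A limit law for random walk in a random environment}, Compositio Math. \textbf{30} (1975).

\bibitem{Lac} H. Lacoin, \emph{The scaling limit of polymer pinning dynamics and a one dimensional Stefan freezing problem}, Comm. Math. Phys. \textbf{331} (2014). arXiv:1204.1253.

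\bibitem{LT} H. Lacoin and A. Teixeira, \emph{A mathematical perspective on metastable wetting}, Electron. J. Probab. \textbf{20} (2015). arXiv:1312.7732.

\bibitem{LY} H. Lacoin and S. Yang, \emph{Metastability for expanding bubbles on a sticky substrate}, arXiv:2007.07832.

\bibitem{LN} D. K. Lubensky and D. R. Nelson, \emph{Single molecule statistics and the polynucleotide unzipping transition}, Phys. Rev. E \textbf{65} (2002). arXiv:cond-mat/0107423.

\bibitem{MR} R. A. Martin and D. Randall, \emph{Sampling adsorbing staircase walks using a new Markov chain decomposition method}, Proc. 41st IEEE Symposium on Foundations of Computer Science, 2000.

\bibitem{Wil} D. B. Wilson, \emph{Mixing times of lozenge tiling and card shuffling Markov chains}, Ann. Appl. Probab. \textbf{14} (2004).

\bibitem{Yang} S. Yang, \emph{Cutoff for polymer pinning dynamics in the repulsive phase}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{57} (2021). arXiv:1909.04635.

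\end{thebibliography}

\end{document}
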